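\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Brnr}{\Br_{\mathrm{nr}}}
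\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\m}{^{\times}}

\begin{document}

\title{The number of parameters of a generic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polynomial over $k(t_1,\dots,t_m)$ is called generic for a finite group $G$ if it has Galois group $G$ and every $G$-Galois extension of a field containing $k$ can be obtained from it by specializing the parameters. The least possible $m$ is the generic dimension of $G$. It is bounded below by the essential dimension of $G$. In 2002 Jensen, Ledet and Yui conjectured that the two numbers agree whenever a generic polynomial exists.

We prove that, over every infinite field and for every group with a generic polynomial, they differ by at most one. We also prove that the classical source of generic polynomials, rational fields of invariants, cannot give a bound of this kind: the number of parameters it requires can exceed the essential dimension by a fixed proportion, for groups of arbitrarily large essential dimension. It follows that our bound is sharp.
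\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an infinite field and $G$ a finite group. A monic separable polynomial $P(t,X)\in k(t_1,\dots,t_m)[X]$ is called \emph{generic} for $G$ if
\begin{enumerate}[\upshape(i)]
\item its Galois group over $k(t_1,\dots,t_m)$ is $G$, and
\item for every field $F\supset k$, every Galois field extension of $F$ with group $G$ is the splitting field of $P(a,X)$ for some $a\in F^m$.
\end{enumerate}
The \emph{generic dimension} $\gd_k(G)$ is the least $m$ for which such a polynomial exists, and is $\infty$ if there is none. A systematic account can be found in the book of Jensen, Ledet and Yui \cite{JLY}.

If the parameters are allowed to satisfy algebraic relations, one is led to a second invariant. By a \emph{$G$-field} we mean a finitely generated extension $L/k$ on which $G$ acts by $k$-automorphisms. A \emph{compression} is a faithful $G$-field which embeds equivariantly in $k(V)$ for some linear representation $V$ of $G$. The \emph{essential dimension} $\ed_k(G)$, introduced by Buhler and Reichstein \cite{BR}, is the least transcendence degree of a compression. One always has $\ed_k(G)\le\gd_k(G)$. Jensen, Ledet and Yui \cite[\S8.5]{JLY} conjectured that equality holds as soon as $\gd_k(G)$ is finite. Our aim is to determine exactly how far apart these two numbers can be.

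\begin{example}\label{ex.rational}
Suppose that $L$ is a compression and that $L^G$ is rational (that is, purely transcendental) over $k$. Then $G$ has a generic polynomial with $\trdeg_k L$ parameters. For $L=k(V)$ this goes back to Noether, and the general case is due to Kemper and Mattig \cite{KM}. In particular, the conjecture holds if $\ed_k(G)=1$, by L\"uroth's theorem, and if $k=\C$ and $\ed_k(G)=2$, by Castelnuovo's theorem.
\end{example}

\begin{example}\label{ex.cyclic}
Let $k=\Q$ and let $G$ be cyclic of odd prime order $p$. Swan \cite{Swan} showed that the field of invariants of the regular representation is not rational for $p=47$. Nevertheless, Saltman \cite{Sal82} proved that a generic polynomial exists for every $p$. The number of parameters in the explicit constructions of \cite[Chapter 5]{JLY} is proportional to $p$. On the other hand, $\ed_\Q(G)\le\varphi(p-1)$ by \cite{Led02}, and $\varphi(p-1)/p$ can be arbitrarily small.
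\end{example}

It is convenient to have a name for the best result that the method of Example~\ref{ex.rational} can give. We define the \emph{rational essential dimension} $\rd_k(G)$ as the least transcendence degree of a compression $L$ such that $L^G$ is rational over $k$, and set $\rd_k(G)=\infty$ if there is no such $L$. Thus
\[ \ed_k(G)\le\gd_k(G)\le\rd_k(G). \]
Our first result says that the first gap, when finite, is at most one.

\begin{theorem}\label{thm.main1}
Let $k$ be an infinite field and $G$ a finite group which has a generic polynomial over $k$. Then
\[
\gd_k(G)=\begin{cases}\ed_k(G)&\text{if }\rd_k(G)=\ed_k(G),\\ \ed_k(G)+1&\text{otherwise.}\end{cases}
\]
\end{theorem}

Every upper bound on essential dimension therefore yields generic polynomials with few parameters, provided that some generic polynomial is known. Here are some instances.

\begin{corollary}\label{cor.bounds}
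\begin{enumerate}[\upshape(a)]
\item Let $G'\subset G$ be finite groups. If $G'$ has a generic polynomial over $k$, then $\gd_k(G')\le\gd_k(G)+1$.
\item Let $q=p^e$ be an odd prime power. The cyclic group of order $q$ and the dihedral group of order $2q$ have generic polynomials over $\Q$ with at most $\varphi(p-1)p^{e-1}+1$ parameters.
\item For $n\ge5$, the alternating group $\Alt_n$ has a generic polynomial over $\Q$ with at most $n-2$ parameters.
\end{enumerate}
\end{corollary}

The second gap behaves very differently. Let $\Gamma$ be the binary tetrahedral group $\SL_2(\F_3)$ or the binary icosahedral group $\SL_2(\F_5)$, viewed as a group of unit quaternions. Let $\cO$ be the $\Z$-span of $\Gamma$, with $\Gamma$ acting by left multiplication. For a prime $\ell>5$, choose a simple $\Gamma$-submodule $A_\ell$ of $\cO/\ell\cO$ and set
\[ H_\ell:=A_\ell\rtimes\Gamma. \]
In the tetrahedral case $H_\ell=(\Z/\ell\Z)^2\rtimes\SL_2(\F_3)$.

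\begin{theorem}\label{thm.main2}
Let $r\ge1$, and let $\ell$ be a prime which is sufficiently large in terms of $r$. Let $k$ be a field of characteristic $0$ containing a primitive root of unity of order $20\ell$.
\begin{enumerate}[\upshape(a)]
\item If $\Gamma$ is binary icosahedral, then
\[ \ed_k(H_\ell^r)=8r\qquad\text{and}\qquad 8r+\frac r{35}<\rd_k(H_\ell^r)\le122r. \]
\item If $\Gamma$ is binary tetrahedral, then $\ed_k(H_\ell)=4$ and $4<\rd_k(H_\ell)\le26$.
\end{enumerate}
\end{theorem}

Combining the two theorems, we obtain the following.

\begin{corollary}\label{cor.sharp}
In the setting of Theorem~\ref{thm.main2}, we have $\gd_k(H_\ell^r)=8r+1$ in case \textup{(a)} and $\gd_k(H_\ell)=5$ in case \textup{(b)}. In particular, over $\C$ both alternatives of Theorem~\ref{thm.main1} occur, and $\rd_\C(G)-\gd_\C(G)$ takes arbitrarily large finite values.
\end{corollary}

Thus the conjecture of Jensen, Ledet and Yui holds up to an error of one, and this error cannot be removed.

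We describe the plan of the paper and the earlier work on which it draws. Section~\ref{sect.prelim} recalls basic facts on compressions and generic extensions. Theorem~\ref{thm.main1} is proved in Section~\ref{sect.proof1} by applying Saltman's lifting property \cite{Sal82} to the local ring of a hypersurface. The argument is short, but we have not found it in the literature.

Theorem~\ref{thm.main2} is harder, because one has to control all compressions of a given dimension. In Section~\ref{sect.lattices} we show that every twisted multiplicative action of $\Gamma$ on a lattice of quaternionic type gives a nonzero unramified Brauer class. This is an application of Saltman's method \cite{Sal90}; for the untwisted tetrahedral lattice of rank $4$, the class also appears in the computations of Hoshi, Kang and Yamasaki \cite{HKY}. In Section~\ref{sect.fano} we use the minimal model program and the boundedness of Fano varieties to produce multiplicative actions inside an arbitrary compression. This way of studying finite groups is due to Prokhorov and Shramov \cite{PS} and was applied to essential dimension by Reichstein \cite{Rei}. The principle that large abelian groups of automorphisms come from tori was developed by Moraga; see, for example, \cite{Mor}. In Section~\ref{sect.obstruction} we prove that a small number of additional variables cannot destroy all of the resulting Brauer classes. Theorem~\ref{thm.main2} is deduced in Section~\ref{sect.proof2}.

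\begin{remark}
For the polynomial with $\ed_k(G)+1$ parameters constructed in Section~\ref{sect.proof1}, every $G$-extension is obtained from a point on one fixed hypersurface of the parameter space. The splitting field of this polynomial need not be a compression. This is why Theorems~\ref{thm.main1} and~\ref{thm.main2} are compatible.
\end{remark}

\begin{remark}
Theorem~\ref{thm.main1} holds in every characteristic. The lower bound on $\ell$ in Theorem~\ref{thm.main2} comes from Birkar's boundedness theorem \cite{Bir}, and we have not made it explicit. We do not know whether the value $\ed_k(G)+1$ occurs for $k=\Q$, or in positive characteristic.
\end{remark}

\section{Preliminaries on compressions and generic extensions}\label{sect.prelim}

In this section and the next, $k$ is an arbitrary infinite field. The material of this section is known; we include the short proofs in the form in which we need them.

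\begin{lemma}\label{lem.specialize}
Let $L$ be a compression, $\theta$ a primitive element of $L/L^G$, and $f=\prod_{g\in G}(X-g\theta)$. Let $B\subset L^G$ be a finitely generated $k$-algebra containing the coefficients of $f$. Then for every field $F\supset k$ and every Galois field extension $F'/F$ with group $G$, there is a $k$-homomorphism $\phi\colon B\to F$ such that $F'$ is the splitting field of $\phi(f)$.
\end{lemma}

\begin{proof}
Embed $L$ in $k(V)$. Choose a nonzero $h\in k[V]^G$ such that the ring $k[V][1/h]$ contains $B$, all $g\theta$, and the inverses of all $g\theta-\theta$ with $g\ne1$. By Galois descent, $(V\otimes_kF')^G$ is an $F$-form of the vector space $V\otimes_kF'$. As $F$ is infinite, it contains a point $v$ with $h(v)\ne0$. Evaluation at $v$ is a $G$-equivariant homomorphism $k[V][1/h]\to F'$. It takes $B$ into $F$, and it takes $\theta$ to an element with $|G|$ distinct conjugates. This element generates $F'$ over $F$, and its minimal polynomial is the image of $f$.
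\end{proof}

\begin{proposition}[cf.~\cite{KM}, {\cite[Chapter 8]{JLY}}]\label{prop.basic}
We have $\ed_k(G)\le\gd_k(G)\le\rd_k(G)$. Moreover, $\gd_k(G)=\ed_k(G)$ if and only if $\rd_k(G)=\ed_k(G)$.
\end{proposition}

\begin{proof}
If $L$ is a compression with $L^G=k(t_1,\dots,t_m)$ rational, apply Lemma~\ref{lem.specialize} with $B=k[t_1,\dots,t_m,1/w]$ for a suitable polynomial $w$. It shows that $f$ is generic. Hence $\gd_k(G)\le\rd_k(G)$.

Now let $P(t,X)$ be generic with $m$ parameters, and let $V$ be a faithful representation. Then $k(V)$ is the splitting field over $k(V)^G$ of $P(a,X)$ for some $a\in(k(V)^G)^m$. Let $L\subset k(V)$ be generated over $k(a)$ by the roots of $P(a,X)$. This field is $G$-stable. It is faithful, because the roots generate $k(V)$ over $k(V)^G$. Thus $L$ is a compression, and
\[ \ed_k(G)\le\trdeg_kL=\trdeg_kk(a)\le m. \]
If $m=\ed_k(G)$, then $a_1,\dots,a_m$ are algebraically independent, so $[L:k(a)]=|G|$. Hence $L^G=k(a)$ is rational, and $\rd_k(G)=m$. The converse follows from the two inequalities.
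\end{proof}

A \emph{generic extension} for $G$ over $k$, in the sense of Saltman \cite{Sal82}, is a $G$-Galois algebra $S_0$ over a ring $R_0=k[s_1,\dots,s_N,1/u]$, with the $s_i$ independent variables, such that every $G$-Galois algebra over a field $F\supset k$ is isomorphic to $S_0\otimes_{R_0}F$ for some $k$-homomorphism $R_0\to F$. By a theorem of Ledet \cite{Led00} (see also \cite[Chapter 5]{JLY}), over an infinite field a generic extension exists if and only if a generic polynomial exists.

\begin{lemma}[Saltman's lifting property]\label{lem.lift}
Suppose that $G$ has a generic polynomial over $k$. Let $R$ be a local $k$-algebra with residue field $K$. Then every $G$-Galois algebra $L$ over $K$ is isomorphic to $S\otimes_RK$ for some $G$-Galois algebra $S$ over $R$.
\end{lemma}

\begin{proof}
Let $S_0/R_0$ be a generic extension, and let $\psi\colon R_0\to K$ induce $L$. Lift $\psi(s_1),\dots,\psi(s_N)$ to $R$. The value of $u$ at these lifts is a unit, since $\psi(u)\neq0$. So $\psi$ lifts to $R_0\to R$, and we take $S=S_0\otimes_{R_0}R$.
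\end{proof}

\section{Proof of Theorem~\ref{thm.main1}}\label{sect.proof1}

Set $d=\ed_k(G)$. By Proposition~\ref{prop.basic}, it is enough to construct a generic polynomial with $d+1$ parameters.

Let $L\subset k(V)$ be a compression of transcendence degree $d$, and set $K=L^G$. Being a subextension of $k(V)/k$, the extension $K/k$ is finitely generated and separable. It therefore has a separating transcendence basis, and by the primitive element theorem $K=k(y_1,\dots,y_{d+1})$ for some $y_i\in K$. Let $R$ be the localization of the polynomial ring $k[t]=k[t_1,\dots,t_{d+1}]$ at the kernel of the map $t_i\mapsto y_i$. This is a regular local ring with fraction field $k(t)$ and residue field $K$.

By Lemma~\ref{lem.lift} there is a $G$-Galois algebra $S$ over $R$ with $S\otimes_RK\simeq L$. Since $L$ is a field, $S$ is local. Since $S$ is \'etale over $R$, it is regular, and hence a domain. Its fraction field $\widetilde L$ is thus a Galois extension of $k(t)$ with group $G$.

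Choose $\widetilde\theta\in S$ whose image $\theta\in L$ is a primitive element over $K$, and set
\[ P(t,X):=\prod_{g\in G}(X-g\widetilde\theta)\in R[X]. \]
The elements $g\widetilde\theta$ are distinct, because their images in $L$ are. So $P$ is separable, with splitting field $\widetilde L$ and Galois group $G$.

The coefficients of $P$ lie in $k[t,1/w]$ for some $w\in k[t]$ with $w(y)\ne0$. Apply Lemma~\ref{lem.specialize} to $f=P(y,X)$ and $B=k[y_1,\dots,y_{d+1},1/w(y)]$. For every $G$-Galois field extension $F'/F$ with $F\supset k$, we obtain $\phi\colon B\to F$ such that $F'$ is the splitting field of $\phi(f)=P(\phi(y),X)$. Hence $P$ is generic. \qed

\begin{proof}[Proof of Corollary~\ref{cor.bounds}]
A compression for $G$ is a compression for every subgroup $G'$, so $\ed_k(G')\le\ed_k(G)$. This gives (a).

The groups in (b) have generic polynomials over $\Q$ by \cite{Sal82}. They are subgroups of $\Z/q\Z\rtimes(\Z/q\Z)\m$, whose essential dimension over $\Q$ is at most $\varphi(p-1)p^{e-1}$ by \cite{Led02}.

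For (c), the field $\Q(x_1,\dots,x_n)^{\Alt_n}$ is rational by a recent theorem of Scavia, Tschinkel and Zhang \cite{STZ}. So $\Alt_n$ has a generic polynomial over $\Q$, and $\ed_\Q(\Alt_n)\le n-3$ by \cite{BR}.
\end{proof}

\section{Quaternionic lattices and monomial extensions}\label{sect.lattices}

From now until the end of Section~\ref{sect.obstruction}, the base field is $\C$.

\subsection{Quaternionic lattices}
Let $\Gamma$ be binary tetrahedral or binary icosahedral. Let $W=\cO\otimes\Q$ be its $\Q$-span in the quaternions, and set $n=\dim_\Q W$. Thus $n=4$ or $n=8$, respectively. Since $W$ is a division algebra, it is an irreducible $\Q[\Gamma]$-module, and no $\gamma\neq1$ fixes a nonzero vector of $W$. The central element $z=-1$ acts as $-1$. Every $\omega\in\Gamma$ of order $3$ satisfies $1+\omega+\omega^2=0$ on $W$.

\begin{definition}
A $\Gamma$-lattice $M$ is \emph{quaternionic} if $M\otimes\Q\simeq W^a$ for some $a\ge1$.
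\end{definition}

Rational representations of finite groups are self-dual. Hence the dual $M^\vee$ of a quaternionic lattice is again quaternionic.

\begin{lemma}\label{lem.cohomology}
Let $M$ be a quaternionic lattice. Then
\begin{enumerate}[\upshape(a)]
\item the group of coinvariants $M_\Gamma$ is zero, and $H^1(\Gamma,M)=0$;
\item $H^2(\Gamma,M)$ is an elementary abelian $2$-group of order at least $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The actions of $z$ and $\omega$ show that $M_\Gamma$ is killed by $2$ and by $3$, so it is zero. A central element acts trivially on cohomology, so $H^i(\Gamma,M)$ is killed by $2$ for $i\ge1$. Since $1+\omega+\omega^2=0$, the element $\omega$ has no nonzero fixed vector in any subquotient of $M/2M$. The sequence $0\to M\xrightarrow{2}M\to M/2M\to0$ now gives
\[ H^1(\Gamma,M)\simeq(M/2M)^\Gamma=0,\qquad H^2(\Gamma,M)\simeq H^1(\Gamma,M/2M). \]

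Let $U$ be a simple submodule of $M/2M$. It is a module for $\overline\Gamma=\Gamma/\langle z\rangle$. The maps
\[ H^1(\overline\Gamma,U)\to H^1(\Gamma,U)\to H^1(\Gamma,M/2M) \]
are injective, the second because $(M/2M)/U$ has no nonzero invariants. It remains to show that $H^1(\overline\Gamma,U)$ has order at least $4$.

If $\overline\Gamma=\Alt_4=\F_4\rtimes\F_4\m$, then $U=\F_4$, with the normal subgroup $\F_4$ acting trivially. Here $H^1(\overline\Gamma,U)=\Hom_{\F_4\m}(\F_4,\F_4)$ has order $4$.

If $\overline\Gamma=\Alt_5=\SL_2(\F_4)$, there are three simple $\F_2[\overline\Gamma]$-modules. The only one on which an element of order $3$ has no nonzero fixed vector is the natural module $U=\F_4^2$. Thus $H^1(\overline\Gamma,U)$ is an $\F_4$-vector space, and we need only check that it is nonzero. Let $\Alt_5$ act transitively on six points, and let $\widetilde U=\F_2^6/\langle(1,\dots,1)\rangle$. An element of order $3$ acts as a product of two $3$-cycles, so its only nonzero fixed vector in $\widetilde U$ has odd weight. Hence the $4$-dimensional submodule of vectors of even weight is $U$. The sequence $0\to U\to\widetilde U\to\F_2\to0$ does not split, because $\Alt_5$ preserves no partition of the six points into two triples. So $H^1(\overline\Gamma,U)\ne0$.
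\end{proof}

\subsection{Monomial extensions}

\begin{definition}
Let $G$ be a finite group and $L'\subset L$ an extension of $G$-fields. Let $E$ be a $G$-stable subgroup with $(L')\m\subset E\subset L\m$. We say that $L/L'$ is \emph{monomial}, with \emph{group of monomials} $E$ and \emph{lattice} $M=E/(L')\m$, if $M$ is free of finite rank and lifts to $E$ of a basis of $M$ are algebraically independent over $L'$ and generate $L$ over $L'$.
\end{definition}

For a finitely generated extension $K/\C$, we write $\Brnr(K)$ for the group of classes in $\Br(K)$ which are unramified at every discrete valuation of $K$ trivial on $\C$. It is the Brauer group of any smooth projective model of $K$, it is functorial in $K$, and it vanishes if $K$ is rational; see \cite{CTS}.

\begin{proposition}[cf.~\cite{Sal90}]\label{prop.brauer}
Let $L/\C$ be a monomial extension of $\Gamma$-fields whose lattice $M$ is quaternionic. Then $\Brnr(L^\Gamma)$ contains an element of order $2$.
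\end{proposition}

\begin{proof}
Every subgroup $D\subset\Gamma$ acts freely on the $3$-sphere. Hence $H^2(D,\C\m)=0$, and $H^3(D,\C\m)\simeq H^4(D,\Z)$ is cyclic; see \cite[VI.9]{Brown}. Let $E$ be the group of monomials. From $1\to\C\m\to E\to M\to0$ we obtain
\[ H^2(\Gamma,E)\simeq\ker\bigl[H^2(\Gamma,M)\to H^3(\Gamma,\C\m)\bigr]. \]
By Lemma~\ref{lem.cohomology}(b), this group contains an element $\alpha$ of order $2$.

The $\C$-span of $E$ is a Laurent polynomial ring with fraction field $L$ and group of units $E$. By unique factorization, $L\m/E$ is a permutation module, so $H^1(\Gamma,L\m/E)=0$. Therefore $H^2(\Gamma,E)$ injects into $H^2(\Gamma,L\m)\subset\Br(K)$, where $K=L^\Gamma$.

We claim that $\alpha$ is unramified. Let $v$ be a discrete valuation of $K$ trivial on $\C$, and $w$ an extension to $L$, with decomposition group $D$ and inertia group $I$. Let $L_w/K_v$ be the extension of completions, and let $\mathfrak m_w\subset R_w\subset L_w$ be the maximal ideal and the valuation ring. The image of $\alpha$ in $\Br(K_v)$ comes from $H^2(D,E)$, so we may assume that $D\ne1$. Then $M_D$ is finite, and the $D$-invariant homomorphism $M\to\Z$ induced by $w$ is zero. Thus $E\subset R_w\m$.

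If $I=1$, then $L_w/K_v$ is unramified. Our class comes from $H^2(D,R_w\m)$, and so it is unramified at $v$.

If $I\ne1$, then $\prod_{\gamma\in I}\gamma e\in\C\m$ for every $e\in E$, because $M^I=0$. As $I$ acts trivially on the residue field, the residue of $e^{|I|}$ lies in $\C\m$, and hence so does the residue of $e$. This shows that $E$ is contained in the $D$-module $\C\m\times(1+\mathfrak m_w)$. The group $1+\mathfrak m_w$ is uniquely divisible and $H^2(D,\C\m)=0$. Hence $\alpha$ vanishes in $\Br(K_v)$.
\end{proof}

\begin{corollary}\label{cor.brauer}
Let $L/\C$ be a monomial extension of $H_\ell$-fields. Suppose that $A_\ell$ acts trivially on its lattice $M$, and that $M$ is quaternionic as a $\Gamma$-lattice. Then $\Brnr(L^{H_\ell})$ contains an element of order $2$.
\end{corollary}

\begin{proof}
The group $A_\ell$ multiplies each monomial by a constant, through a homomorphism $M\to\Hom(A_\ell,\C\m)$. Hence $L^{A_\ell}$ is generated by the invariant monomials. It is a monomial extension of $\C$ whose lattice, the kernel of this homomorphism, has finite index in $M$. Now apply Proposition~\ref{prop.brauer} to $L^{A_\ell}$.
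\end{proof}

\section{Fano fibrations}\label{sect.fano}

\subsection{Results from birational geometry}
All base fields $K$ below are finitely generated over $\C$. Their algebraic closures $\overline K$ are abstractly isomorphic to $\C$, so results on complex varieties apply over $\overline K$. A \emph{Fano variety} over $K$ is a geometrically integral projective variety $Z$ with terminal singularities and ample $-K_Z$. We call an extension $L/K$ \emph{rationally connected} if $L$ is the function field of a geometrically integral, geometrically rationally connected projective $K$-variety. A $G$-field is \emph{unirational} if it is a subfield of a rational extension of $\C$.

We use the following known results.
\begin{enumerate}[\upshape(F1)]
\item (Minimal model program; \cite{BCHM}, \cite{Pro}.) If $L\ne\C$ is a unirational $G$-field, then there is a $G$-stable subfield $K$ and a Fano variety $Z$ over $K$ of positive dimension such that $L=K(Z)$ and $G$ acts on $Z$ by semilinear automorphisms. If $L/K$ is rationally connected and $L\ne K$, then $L=K'(Z)$ for an intermediate field $K'$ and a Fano variety $Z$ over $K'$ of positive dimension whose class group $\Cl(Z)$ has rank one.
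\item (Birkar \cite{Bir}.) For every $N$ there are integers $d,m\geq1$ with the following property. For every Fano variety $Z$ of dimension at most $N$, the divisor $-dK_Z$ is Cartier and very ample, and both its degree and $h^0(Z,-dK_Z)$ are at most $m$.
\item (Zhang \cite{Zha}; Graber, Harris and Starr \cite{GHS}.) A complex projective variety with klt singularities and ample anticanonical divisor is rationally connected. A tower of rationally connected extensions is rationally connected.
\item (Koll\'ar and Zhuang \cite{KZ}, building on Haution \cite{Hau}.) If $p$ is a prime and $(\Z/p\Z)^s$ acts faithfully on a rationally connected complex variety of dimension $e$, then $s\le pe/(p-1)$.
\end{enumerate}

\subsection{Large abelian groups}

\begin{lemma}\label{lem.torus}
For every $N$ there is a number $\ell_0(N)$ with the following property. Let $\ell>\ell_0(N)$ be a prime, $K$ a $G$-field, and $Z$ a Fano variety of dimension at most $N$ over $K$ with a semilinear action of $G$. Let $B$ be a normal elementary abelian $\ell$-subgroup of $G$ acting trivially on $K$. Then there is a $G$-stable intermediate field $K\subset L'\subset K(Z)$ such that $K(Z)/L'$ is monomial, $B$ acts trivially on $L'$, and every element of $B$ multiplies every monomial by a constant.
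\end{lemma}

\begin{proof}
Take $d$ and $m$ as in (F2), and set $V=H^0(Z,-dK_Z)$. The group $G$ acts semilinearly on $V$, and $B$ acts linearly. Write $V=\bigoplus_{\chi\in\Xi}V_\chi$, where $\Xi$ is the set of characters of $B$ occurring in $V$; thus $|\Xi|\le m$. Let $R\subset\Z^\Xi$ be generated by the vectors $(a_\chi)$ satisfying
\[ \prod_{\chi}\chi^{a_\chi}=1\qquad\text{and}\qquad\sum_\chi|a_\chi|\le2m. \]
For fixed $m$ there are only finitely many possibilities for the group $\Z^\Xi/R$. Choose $\ell_0(N)$ larger than every prime dividing the order of the torsion subgroup of one of these groups. Let $\Lambda$ be $\Z^\Xi/R$ modulo torsion. For $\ell>\ell_0(N)$, the natural map $\Z^\Xi\to\Hom(B,\C\m)$ factors through $\Lambda$. Since $B$ is normal, $G$ permutes $\Xi$ and acts on $\Lambda$.

Grade $\Sym(V)$ by $\Lambda$, giving $V_\chi$ the weight $[\chi]$. Let $J\subset\Sym(V)$ be the homogeneous prime ideal of $Z$, and $J_m$ its part of degree $m$. By the definition of $R$, two products of $m$ eigenvectors on which $B$ acts by the same character have the same weight. So every $B$-stable subspace of $\Sym^m(V)$ is $\Lambda$-graded; in particular, $J_m$ is. A variety of degree at most $m$ is cut out set-theoretically by forms of degree $m$. Hence $J$ is the radical of the ideal generated by $J_m$. As $\Lambda$ is torsion-free, $J$ is $\Lambda$-graded.

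Thus the domain $\Sym(V)/J$ is graded by degree and by weight, and $G$ permutes its graded pieces. Let $E\subset K(Z)\m$ be the group of quotients $p/q$, where $p$ and $q$ are nonzero, homogeneous for both gradings, and of the same degree. Taking weights gives a $G$-equivariant homomorphism $E\to\Lambda$; call its image $M$. The elements of weight zero, together with $0$, form a $G$-stable field $L'\supset K$.

Clearing denominators, we see that elements of $E$ of distinct weights are linearly independent over $L'$. Hence the $L'$-span of $E$ is a Laurent polynomial ring in lifts of a basis of $M$. Its fraction field is $K(Z)$, because $E$ contains the ratios of the members of an eigenbasis of $V$. So $K(Z)/L'$ is monomial. Finally, $B$ acts on an element of weight $\mu$ by the image of $\mu$ in $\Hom(B,\C\m)$.
\end{proof}

\begin{proposition}\label{prop.chain}
Let $G$ be a finite group with a normal elementary abelian $\ell$-subgroup $A$, where $\ell>\ell_0(N)$. Let $L$ be a unirational $G$-field with $\trdeg_\C L\le N$. Then there is a chain of $G$-stable subfields
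\[ L=L_0\supset L_1\supset\dots\supset L_s=\C \]
in which each step $L_\nu/L_{\nu+1}$ has positive transcendence degree and is of one of the following two types.
\begin{enumerate}[\upshape(a)]
\item \emph{Fano step:} $L_\nu$ is the function field of a Fano variety over $L_{\nu+1}$, and every element of $A$ acting trivially on $L_{\nu+1}$ acts trivially on $L_\nu$.
\item \emph{Monomial step:} $L_\nu/L_{\nu+1}$ is monomial, and every element of $A$ acting trivially on $L_{\nu+1}$ multiplies every monomial by a constant.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $L\ne\C$, and write $L=K(Z)$ as in (F1). Let $B$ be the kernel of the action of $A$ on $K$. If $B$ acts trivially on $L$, take $L_1=K$; this is a Fano step. Otherwise take $L_1=L'$ as in Lemma~\ref{lem.torus}. Then $L_1\ne L$, and every element of $A$ acting trivially on $L_1$ lies in $B$. So this is a monomial step. In either case $L_1$ is a unirational $G$-field of smaller transcendence degree, and we continue by induction.
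\end{proof}

\subsection{Splitting Brauer classes}

\begin{lemma}\label{lem.kernel}
Let $L/K$ be a rationally connected extension of transcendence degree $e$. If the kernel of $\Br(K)\to\Br(L)$ contains $(\Z/2\Z)^c$, then $c\le3e$.
\end{lemma}

\begin{proof}
The $2$-rank of the kernel is subadditive in towers, and a subextension of $L/K$ is again rationally connected. By (F1) and induction on $e$, we may therefore assume that $L=K(Z)$, where $Z$ is Fano of dimension $e\ge1$ and $\Cl(Z)$ has rank one.

Let $U$ be the smooth locus of $Z$; bars denote base change to $\overline K$. The invertible functions on $\overline U$ are constant, and $\Pic(\overline U)=\Cl(\overline Z)$ is finitely generated because $\overline Z$ is rationally connected. The Hochschild--Serre spectral sequence gives an exact sequence
\[ 0\to\Cl(Z)\to\Cl(\overline Z)^{\Gal(\overline K/K)}\to\Br(K)\to\Br(U), \]
and $\Br(U)$ injects into $\Br(L)$. Thus our kernel is a finite quotient of $\Cl(\overline Z)^{\Gal(\overline K/K)}$, which is a finitely generated group of rank one. It follows that $c\le1+t$, where $\Cl(\overline Z)[2]\simeq(\Z/2\Z)^t$.

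By Kummer theory, $\overline U$ has a connected \'etale Galois cover with group $(\Z/2\Z)^t$. The normalization $Z'$ of $\overline Z$ in this cover is \'etale over $\overline Z$ in codimension one. Hence $Z'$ is klt and $-K_{Z'}$ is ample. By (F3) and (F4), $t\le2e$. So $c\le1+2e\le3e$.
\end{proof}

\section{An obstruction to rationality}\label{sect.obstruction}

The lower bounds in Theorem~\ref{thm.main2} follow from the next result, which applies to all faithful unirational $H_\ell^r$-fields. Recall that $n=4$ in the tetrahedral case and $n=8$ in the icosahedral case.

\begin{theorem}\label{thm.obstruction}
Let $r\geq1$ and $N=(n+1)r$, and let $\ell>\max(\ell_0(N),N+1)$ be a prime. Set $G=H_\ell^r$. Let $L$ be a faithful unirational $G$-field with $\trdeg_\C L=nr+j$, where $j\le r$. Then $j\ge0$. Moreover, $\Brnr(L^G)\ne0$ in each of the following cases:
\begin{enumerate}[\upshape(a)]
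\item $\Gamma$ is binary icosahedral and $j\le r/35$;
\item $r=1$ and $j=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $G=G_1\times\dots\times G_r$, with $G_i=A_i\rtimes\Gamma_i$, and set $A=A_1\times\dots\times A_r$. Let $W_i$ be the representation of $G$ on $W$ through $\Gamma_i$. Fix a chain $L_0\supset\dots\supset L_s$ as in Proposition~\ref{prop.chain}. For a monomial step, let $E_\nu$ be its group of monomials and $M_\nu$ its lattice. Since $\ell>N+1$, the group $\GL_N(\Z)$ has no element of order $\ell$. Hence $A$ acts trivially on $M_\nu$, which is thus a $\Gamma^r$-lattice.

\medskip\noindent
\textbf{Step 1. Locating the quaternionic lattices.}
Let $\nu(i)$ be the largest $\nu$ such that $A_i$ acts nontrivially on $L_\nu$. The step with index $\nu=\nu(i)$ is monomial. The rule $e\mapsto(a\mapsto a(e)/e)$ defines a nonzero equivariant homomorphism
\[ \lambda_i\colon M_\nu\to\Hom(A_i,\C\m). \]
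Let $\varepsilon_i\in\Q[\Gamma^r]$ be the central idempotent corresponding to $W_i$, and set
\[ M(i):=M_\nu\cap\varepsilon_i(M_\nu\otimes\Q). \]
The integer $\delta=|\Gamma|^r$ is prime to $\ell$, and $\delta\varepsilon_i\in\Z[\Gamma^r]$. The module $\Hom(A_i,\C\m)$ is a quotient of the quaternionic lattice $\cO^\vee$, so $\delta\varepsilon_i$ acts on it as multiplication by $\delta$. Since $\delta\varepsilon_iM_\nu\subset M(i)$, we conclude that $\lambda_i$ is nonzero on $M(i)$. In particular, $M(i)$ is a quaternionic $\Gamma_i$-lattice, on which the other factors of $G$ act trivially.

For each monomial step we may therefore write
\[ M_\nu\otimes\Q\simeq W'_\nu\oplus\bigoplus_{\nu(i)=\nu}W_i \]
for some representation $W'_\nu$. Counting transcendence degrees gives
\begin{equation}\label{e.excess}
j=\sum_{\text{monomial steps}}\dim W'_\nu+\sum_{\text{Fano steps}}\trdeg(L_\nu/L_{\nu+1}).
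\end{equation}
In particular, $j\ge0$.

\medskip\noindent
\textbf{Step 2. Counting the bad indices.}
Call $i$ \emph{good} if $G_i$ acts trivially on $L_{\nu(i)+1}$, and \emph{bad} otherwise. Let $b$ be the number of bad indices. We claim that in cases (a) and (b)
\begin{equation}\label{e.bad}
b\le5j/4.
\end{equation}
In case (b), equation \eqref{e.excess} shows that the chain has only one step. Then $L_1=\C$ and $b=0$.

Now let $\Gamma$ be binary icosahedral. This group is perfect, and its proper normal subgroups are central. If a normal subgroup of $\Gamma^c$ contains an element whose $i$th coordinate is not central, then, taking commutators, we see that it contains the whole $i$th factor. Consequently, if $\Gamma^c$ acts on a set and each factor acts nontrivially, then the kernel of the action is a $2$-group, and a subgroup $(\Z/5\Z)^c$ acts faithfully.

For a bad index $i$, let $\mu(i)$ be the largest $\mu$ such that $\Gamma_i$ acts nontrivially on $L_\mu$. Then $\mu(i)>\nu(i)$. Fix $\mu$, and let $c$ be the number of bad $i$ with $\mu(i)=\mu$.

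If the step $\mu$ is a Fano step, then $(\Z/5\Z)^c$ acts faithfully on $L_\mu$ over $L_{\mu+1}$. By (F3) and (F4), $c\le\frac54\trdeg(L_\mu/L_{\mu+1})$.

Suppose that the step $\mu$ is monomial, and let $\mu(i)=\mu$. If $\Gamma_i$ acted trivially on $M_\mu$, it would act on $L_\mu$ through a homomorphism to the abelian group $\Hom(M_\mu,L_{\mu+1}\m)$. As $\Gamma_i$ is perfect, this contradicts the definition of $\mu(i)$. So $\Gamma_i$ acts nontrivially on $M_\mu$. Since $\nu(i)\ne\mu$, it acts nontrivially on $W'_\mu$. Hence $(\Z/5\Z)^c$ acts faithfully on $W'_\mu$, and $c\le\dim W'_\mu$.

Summing over $\mu$ and using \eqref{e.excess}, we obtain \eqref{e.bad}.

\medskip\noindent
\textbf{Step 3. The subfield attached to a good index.}
Let $i$ be good and $\nu=\nu(i)$. Let $E(i)\subset E_\nu$ be the preimage of $M(i)$, and set $Q=L_{\nu+1}\m/\C\m$. We have an exact sequence of $G$-modules
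\[ 0\to Q\to E(i)/\C\m\to M(i)\to0, \]
on all of whose terms $A_i$ acts trivially. The group $Q$ is free abelian, since it embeds in the group of divisors of a normal projective model of $L_{\nu+1}$. Because $i$ is good, $\Gamma_i$ acts trivially on $Q$. By Lemma~\ref{lem.cohomology}(a),
\[ \Ext^1_{\Gamma_i}(M(i),Q)=H^1(\Gamma_i,M(i)^\vee\otimes Q)=0,\qquad\Hom_{\Gamma_i}(M(i),Q)=0. \]
So $Q$ has a unique $G_i$-stable complement in $E(i)/\C\m$. As $G_i$ is normal in $G$, this complement is $G$-stable. Let $E^0(i)\subset L\m$ be its preimage, and let $F_i$ be the field generated by $E^0(i)$. Then $F_i/\C$ is a monomial extension of $G$-fields with lattice $M(i)$.

The group $G_i$ acts faithfully on $F_i$. Indeed, the kernel lies in the simple module $A_i$, and it is not all of $A_i$ because $\lambda_i$ is nonzero on $M(i)$.

For $i'\ne i$, the group $G_{i'}$ acts trivially on $F_i$. Indeed, an element $g\in G_{i'}$ acts trivially on $M(i)$, so it multiplies monomials by a character $M(i)\to\C\m$. This character is $\Gamma_i$-invariant, since $g$ commutes with $\Gamma_i$. It is trivial by Lemma~\ref{lem.cohomology}(a).

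\medskip\noindent
\textbf{Step 4. The compositum.}
Let $F\subset L$ be the compositum of the fields $F_i$ over all good $i$. We claim that the $F_i$ are algebraically independent over $\C$, and that $L/F$ is rationally connected.

Consider a monomial step $\nu$. The direct sum of the $M(i)$, over good $i$ with $\nu(i)=\nu$, is saturated in $M_\nu$. To see this, suppose that $x=\sum x_i\in M_\nu$ with $x_i\in M(i)\otimes\Q$. Let $z_i\in\Gamma_i$ be the central involution and $\omega_i\in\Gamma_i$ an element of order $3$. Then
\[ 2x_i=(1-z_i)x\qquad\text{and}\qquad3x_i=(2-\omega_i-\omega_i^2)x \]
lie in $M_\nu$, and hence so does $x_i$.

Let $\mathbf y_\nu$ be a family consisting of lifts to $E^0(i)$ of a basis of $M(i)$, for all good $i$ with $\nu(i)=\nu$. For a Fano step, let $\mathbf y_\nu$ be empty. The family $\mathbf y_\nu$ is algebraically independent over $L_{\nu+1}$. The extension $L_\nu/L_{\nu+1}(\mathbf y_\nu)$ is rational for a monomial step, by saturation, and is the function field of a Fano variety for a Fano step. In both cases it is rationally connected.

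It follows that $\mathbf y_0,\dots,\mathbf y_{\nu-1}$ are together algebraically independent over $L_\nu$. For $\nu=s$ this proves the first claim. It also shows that $L_\nu F/L_{\nu+1}F$ is obtained from $L_\nu/L_{\nu+1}(\mathbf y_\nu)$ by adjoining the independent variables $\mathbf y_0,\dots,\mathbf y_{\nu-1}$ to both fields. So every step of the tower
\[ L=L_0F\supset L_1F\supset\dots\supset L_sF=F \]
is rationally connected, and the second claim follows from (F3).

\medskip\noindent
\textbf{Step 5. Conclusion.}
Write $G=G'\times G''$, where $G'$ is the product of the good factors and $G''$ the product of the bad ones. By Step 3, $G''$ acts trivially on $F$ and $G'$ acts faithfully. The subextension $L^{G''}/F$ of $L/F$ is rationally connected. By Galois descent, $L^{G''}=L^G\otimes_{F^G}F$. Hence $L^G/F^G$ is rationally connected as well. By \eqref{e.bad}, its transcendence degree $e$ satisfies
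\[ e\le nr+j-n(r-b)=j+nb\le11j. \]

The field $F^G$ is the function field of $\prod_{i\text{ good}}Y_i$, where $Y_i$ is a smooth projective model of $F_i^{G_i}$. By Corollary~\ref{cor.brauer}, each $\Br(Y_i)$ contains an element of order $2$. The pull-backs of these elements to the product are independent, as one sees by restricting to the factors. Thus $\Brnr(F^G)$ contains $(\Z/2\Z)^{r-b}$.

If $\Brnr(L^G)=0$, this subgroup lies in the kernel of $\Br(F^G)\to\Br(L^G)$. Lemma~\ref{lem.kernel} then gives $r-b\le3e\le33j$, so that $r\le(33+\frac54)j$. This is impossible in cases (a) and (b).
\end{proof}

\section{Proof of Theorem~\ref{thm.main2}}\label{sect.proof2}

We begin with the upper bounds. Both $\ed_k$ and $\rd_k$ are subadditive with respect to direct products, so we may take $r=1$. The use of tori as compressions goes back to \cite{BR} and \cite{Led02}, and the wreath product argument below is Saltman's \cite{Sal82}.Consider the split tori $P=\Z[\Gamma]\otimes\Gm$ and $T=\cO\otimes\Gm$. The surjection $\Z[\Gamma]\to\cO$ gives a $\Gamma$-equivariant surjection $\pi\colon P\to T$. Using a primitive $\ell$th root of unity in $k$, identify the $\ell$-torsion subgroups $P[\ell]$ and $T[\ell]$ with $\F_\ell[\Gamma]$ and $\cO/\ell\cO$. By Maschke's theorem there is a decomposition of $\Gamma$-modules $P[\ell]=A_\ell\oplus A'$ in which $\pi$ maps the first summand isomorphically onto $A_\ell\subset T[\ell]$.

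The torus $P$ is an open subset of the vector space $k^\Gamma$. The group $P[\ell]\rtimes\Gamma$, and with it the subgroup $H_\ell$, acts linearly on $k^\Gamma$. The group $H_\ell$ also acts faithfully on $T$, with $A_\ell$ acting by translations, and $\pi$ is $H_\ell$-equivariant. Hence $k(T)$ is a compression, and
\[ \ed_k(H_\ell)\le\dim T=n. \]

Since $k$ contains $\sqrt{-1}$ and $\sqrt5$, the group $\Gamma$ has a faithful two-dimensional representation $V_0$ over $k$. The field $k(V_0)^\Gamma$ is rational, by L\"uroth's theorem and Hilbert's Theorem 90. Set $V=k^\Gamma\oplus V_0$ and $L=k(V)^{A'}$. Then $L$ is a compression for $H_\ell$, and
\[ L^{H_\ell}=\bigl(k(V)^{P[\ell]}\bigr)^\Gamma=k(V_0)(x_\gamma^\ell:\gamma\in\Gamma)^\Gamma, \]
where the $x_\gamma$ are the coordinates on $k^\Gamma$. The group $\Gamma$ permutes the variables $x_\gamma^\ell$ and acts faithfully on $k(V_0)$. By the no-name lemma (see \cite{CTS}), $L^{H_\ell}$ is rational over $k(V_0)^\Gamma$, and hence over $k$. Thus
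\[ \rd_k(H_\ell)\le|\Gamma|+2, \]
which is $122$ in case (a) and $26$ in case (b).

It remains to prove the lower bounds. Take $\ell$ as in Theorem~\ref{thm.obstruction}, with $r=1$ in case (b), and set $G=H_\ell^r$. A compression for $G$ over $k$, together with a rational structure on its field of invariants if there is one, is defined over a finitely generated subfield of $k$. Embedding this subfield in $\C$, we reduce to the case $k=\C$.

A compression $L$ over $\C$ is a faithful unirational $G$-field. By Theorem~\ref{thm.obstruction}, $\trdeg_\C L\ge nr$, and therefore $\ed_k(G)=nr$. If $L^G$ is rational, then $\Brnr(L^G)=0$. The same theorem then gives $\trdeg_\C L>8r+r/35$ in case (a) and $\trdeg_\C L>4$ in case (b). \qed

\begin{proof}[Proof of Corollary~\ref{cor.sharp}]
For the groups in question, $\ed_k(G)<\rd_k(G)<\infty$. By Proposition~\ref{prop.basic} they have generic polynomials, and Theorem~\ref{thm.main1} gives $\gd_k(G)=\ed_k(G)+1$. In case (a) it follows that $\rd_k(G)-\gd_k(G)>r/35-1$. The other alternative of Theorem~\ref{thm.main1} occurs by Example~\ref{ex.rational}.
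\end{proof}

\end{document}
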